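\documentclass[oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nic}{\mathfrak{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Cot}{\mathrm{Cotor}}
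\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title{On symplectic singularities attached to pointed Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cohomology ring of the Drinfeld double of a finite dimensional complex
pointed Hopf algebra is the coordinate ring of a conical symplectic singularity. The
principal block of the double is Koszul dual to a non-commutative crepant resolution of
this singularity. Thus every finite dimensional Nichols algebra over a finite group,
abelian or not, has an analog of the nilpotent cone.
\end{abstract}

\maketitle

\section{Introduction}

The central question in the classification of pointed Hopf algebras \cite{AS} is which
Yetter-Drinfeld modules have a finite dimensional Nichols algebra. Over abelian groups the
answer belongs to Lie theory \cite{Hec}. Over non-abelian groups most modules can be
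discarded, as Freyre, Gra\~na and Vendramin found for $\mathbf{SL}(2,\mathbb{F}_q)$ and
$\mathbf{GL}(2,\mathbb{F}_q)$ \cite{FGV}; see \cite{HV,AHV,AC,AAH} for later progress. Among
the survivors there are sporadic examples, such as the Fomin-Kirillov algebras of dimensions
$12$, $576$ and $8294400$, with no Lie algebra in sight. One would like to know what
structure is forced by finite dimension alone, and is therefore common to all examples.

A small quantum group $u_q(\mathfrak g)$ remembers $\mathfrak g$ through its cohomology.
Ginzburg and Kumar proved that, when the order of $q$ is large enough, this is the ring of
functions on the nilpotent cone \cite{GK}; small orders are treated in \cite{BNPP}. The
nilpotent cone is the basic example of a \emph{symplectic singularity} \cite{Bea}: a normal
variety whose smooth locus has a symplectic form which extends regularly to any resolution.
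Such a variety is \emph{conical} if it is the spectrum of a connected graded ring and the
form is homogeneous of positive degree. For pointed Hopf algebras beyond quantum groups, the
literature on cohomology concerns mainly finite generation \cite{MPSW,SV,AAPW}, although
three-dimensional field theory suggests that symplectic varieties should appear \cite{CDGG}.
We prove that they always do.

\begin{thm*}
Let $H$ be a finite dimensional pointed Hopf algebra over $\CC$. More generally, let $H$ be
a finite dimensional Hopf algebra whose coradical is a Hopf subalgebra admitting a structure
of Kac algebra. Let $D(H)$ be its Drinfeld double and $R=\Ext^*_{D(H)}(\CC,\CC)$.
\begin{enumerate}
\item $R$ is a finitely generated normal Gorenstein domain concentrated in even degrees, and
$X=\mathrm{Spec}\,R$ is a conical symplectic singularity with a form of degree $2$.
\item The principal block of $D(H)$ is Morita equivalent to a Koszul algebra, whose Koszul
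dual is a non-commutative crepant resolution of $X$.
\item $X$ has a Hamiltonian action of $\CC^\times$ whose only fixed point is the vertex.
\item Let $V$ be the infinitesimal braiding of $H$. The Hilbert series of $R$ is
\[
\sum_\nu m_\nu(v)^2,\qquad m_\nu(v)=\sum_p[\Tor_p^{\nic(V)}(\CC,\CC):\nu]\,v^p,
\]
where $\nu$ runs over the simple Yetter-Drinfeld modules over the coradical. In particular
$\dim X$ is twice the complexity of $\nic(V)$.
\end{enumerate}
\end{thm*}

No classification result enters the proof. For the Fomin-Kirillov algebra of dimension $12$,
the variety $X$ is a fourfold. It has the Hilbert series of one of the isolated symplectic
singularities discovered in \cite{BBF}; see Remark~\ref{rm:fk}.

In sections \ref{se:sheaves} and \ref{se:basic} we realize the projective modules of the
double as nearby cycles. It follows that its basic algebra satisfies the hard Lefschetz
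theorem and the Hodge-Riemann relations. In section \ref{se:modules} we develop harmonic
theory on this algebra, and in section \ref{se:symp} the Lefschetz element produces the
symplectic form. Section \ref{se:hopf} passes from Nichols algebras to arbitrary $H$.

Along the way we need Koszulity of the double, finite generation of its cohomology, and the
fact that $H$ is a cocycle deformation of a bosonization. We prove all three. For earlier
cases see \cite{AJS}, \cite{AAPW} and \cite{AGI,AGu}, respectively.

Our main tools are the theorem of Kapranov and Schechtman \cite{KS} and Saito's Hodge
modules. The description of modules by sheaves goes back to \cite{BFS}, and its extension to
Nichols algebras is suggested in \cite{KS}. The use of nearby cycles and purity is modelled
on \cite{BB,BGS}. Steps 2 and 3 of Proposition~\ref{pr:exact} are finite dimensional versions
of arguments of Corlette and Simpson \cite{Cor,Sim}. The count in Lemma~\ref{lem:pi} follows
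the pattern of Regev's work on polynomial identities and Deligne's on tensor categories.

\section{Preliminaries and conventions}

\subsection{Yetter-Drinfeld modules over $\nic(V)$}
We work over $\CC$. We fix a unitary modular category $\cM$. Thus braids act unitarily on the
spaces $\Hom(\nu,\lambda_1\otimes\dots\otimes\lambda_n)$, and the twists of the simple objects
are roots of unity. The finite dimensional Yetter-Drinfeld modules over a Kac algebra $K$,
for instance over a group algebra, form such a category \cite{Mug}.

We fix $V\in\cM$ such that $B=\nic(V)$ has finitely many non-zero components. Let $\cZ$ be the
category of Yetter-Drinfeld modules over $B$ in $\cM$. It is a non-degenerate braided finite
tensor category \cite{Bes,Shi}. In the example above it is the category of modules over
$D(B\#K)$. Let $\cO$ be the category of $\ZZ$-graded objects of $\cZ$. Since other gradings
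will appear, we call this one the \emph{level}. The level of $V$ is $1$.

The letters $\lambda,\mu,\nu$ denote simple objects of $\cM$. For $\alpha=(\lambda,m)$, put
$\lambda$ in level $m$, with trivial action and coaction. Applying to it the left adjoint of
the forgetful functor to comodules gives the Verma module $\Delta(\alpha)$. The right adjoint
of the forgetful functor to modules gives $\nabla(\alpha)$. Both have underlying object
$B\otimes\lambda$. The head of $\Delta(\alpha)$ and the socle of $\nabla(\alpha)$ are the same
simple object $L(\alpha)$, and these are all the simple objects of $\cO$. Among objects living
in levels $\ge m$, $\Delta(\alpha)$ is the projective cover and $\nabla(\alpha)$ is the
injective hull of $L(\alpha)$. Forgetting levels we get the simple objects $L(\lambda)$ of
$\cZ$.

\subsection{Notations}
We abbreviate $\Tor_p(Y)=\Tor^B_p(\one,Y)$ and $\Cot^q(Y)=\Cot_B^q(\one,Y)$. These are graded
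objects of $\cM$, and a subscript $\alpha$ denotes a multiplicity space. By adjunction,
\begin{equation}\label{eq:adj}
\Ext^p_\cO(Y,\nabla(\alpha))=\Tor_p(Y)_\alpha^*,\qquad
\Ext^q_\cO(\Delta(\alpha),Y)=\Cot^q(Y)_\alpha.
\end{equation}
We put
\[
L=\bigoplus_\lambda L(\lambda),\qquad A=\Ext^*_\cZ(L,L),\qquad R=\Ext^*_\cZ(\one,\one).
\]
The idempotents of $A_0$ are written $e_\lambda$, so that $R=e_\one Ae_\one$. The even part
of $R$ maps to the center of $A$ by $r\mapsto r\otimes\mathrm{id}_L$. We write $A_+$ and $R_+$
for the parts of positive degree. Modules over $A$ are right modules, and we call one
\emph{trivial} if it is killed by $A_+$.

\subsection{Needed lemmas}
The first lemma is familiar from highest weight categories \cite{CPS}.

\begin{lem}\label{lem:ss}
For $Y,Y'\in\cO$ there is a spectral sequence with initial terms
\[
\Ext_\cO^p(Y,\nabla(\alpha))\otimes\Ext_\cO^q(\Delta(\alpha),Y')
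\]
converging to $\Ext_\cO^{p+q}(Y,Y')$. It respects any further grading of $\cO$ and of the
objects involved. If $Y$ is free as a module and cofree as a comodule, then $Y$ is projective.
\end{lem}
\begin{proof}
Let $m$ be the lowest level of $Y$. The map $B\otimes Y_m\to Y$ induces an isomorphism on
$\Tor$ in level $m$, and its cone lives in higher levels. We repeat this with the cone. In the
derived category, $Y$ becomes an iterated extension of objects
$\Tor_p(Y)_\alpha\otimes\Delta(\alpha)[p]$ and of a remainder. As each $\Tor_p(Y)$ has finite
length, the remainder moves to arbitrarily high homological degree. Now apply $\Hom(-,Y')$.

If $Y$ is cofree, so is $Y'\otimes Y$. If $Y$ is also free, we get
$\Ext^i(Y\otimes Y^*,Y')=\Ext^i(Y,Y'\otimes Y)=0$ for $i>0$. Hence $Y\otimes Y^*$ is
projective, and so is the summand $Y$ of $Y\otimes Y^*\otimes Y$.
\end{proof}

\begin{lem}\label{lem:trace}
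The endomorphism algebra of a projective generator of $\cZ$ has a linear form $t$ such that
$t(ab)$ is a non-degenerate symmetric bilinear form.
\end{lem}
\begin{proof}
Since $\cZ$ is non-degenerate, it is unimodular \cite{Shi}, \cite[\S8.10]{EGNO}. Its Nakayama
functor is then the double dual \cite{FSS}, which is isomorphic to the identity because $\cZ$
is braided. This means that the algebra is symmetric.
\end{proof}

\begin{lem}\label{lem:pi}
Assume that $A$ is generated by $A_0$ and $A_1$, and that $R$ is concentrated in even degrees.
If $A$ is not a finite $R$-module, then there is a non-trivial finite dimensional simple
$A$-module killed by $R_+$.
\end{lem}
\begin{proof}
For $Y\in\cZ$ put $\cH(Y)=\bigoplus_i\Ext^{2i}(\one,Y)$. Classes $u\in\cH(Y)$ and
$u'\in\cH(Y')$ have a product $u\otimes u'\in\cH(Y\otimes Y')$, which the braiding takes to
$u'\otimes u$. For the algebra $Y_0=L\otimes L^*$, the ring $\cH(Y_0)$ is the even part $A^\ev$
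of $A$.

By an ideal we mean a graded subfunctor $I\subseteq\cH$ with
$I(Y)\otimes\cH(Y')\subseteq I(Y\otimes Y')$. We call it large if $I(Y_0)$ has finite
codimension, that is, if it contains some $A_{2n}$. By Nakayama's lemma $R_+\cH$ is not large.
Choose an ideal $I\supseteq R_+\cH$ which is maximal among those that are not large. If $I'$
and $I''$ are large then $I'\otimes I''\not\subseteq I$, as one sees by applying the
multiplication of $Y_0$. Therefore $u\otimes u'\in I$ implies $u\in I$ or $u'\in I$.

Let $u_1,\dots,u_r\in A^\ev$, and suppose that
$w=\sum_{s\in\mathbb{S}_r}\mathrm{sgn}(s)\,u_{s(1)}\otimes\dots\otimes u_{s(r)}$ is not in $I$.
Then $w^{\otimes k}\notin I$ for all $k$. Inside $(A^\ev)^{\otimes rk}$, the tensor
$w^{\otimes k}$ generates the simple $\mathbb{S}_{rk}$-module whose diagram has $r$ rows of
length $k$. So this module embeds in $(\cH/I)(Y_0^{\otimes rk})$, and the permutations act on
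it through braid automorphisms of $Y_0^{\otimes rk}$. The square of its dimension is thus at
most
\[
\dim\End(Y_0^{\otimes rk})\le\mathrm{FPdim}(Y_0)^{2rk}.
\]
By the hook formula its dimension is $r^{rk}$ up to a factor of polynomial size in $k$. Hence
$r\le\mathrm{FPdim}(Y_0)$.

For larger $r$ every such $w$ lies in $I$, so $A^\ev/I(Y_0)$ satisfies a standard polynomial
identity. A finitely generated PI algebra has finite dimensional simple modules and nilpotent
Jacobson radical \cite[\S6.3]{Row}. Ours is infinite dimensional, so it has a simple module
$W_0$ not killed by its part of positive degree. Some composition factor of
$W_0\otimes_{A^\ev}A$ is as required.
\end{proof}

\section{Sheaves on symmetric products}\label{se:sheaves}

\subsection{Modules as sheaves}
Let $\Sym^n$ be the space of effective divisors $x_1+\dots+x_n$ on $\CC$. Its origin is the
divisor supported at $0$. A perverse sheaf with values in $\cM$ is a family of ordinary
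perverse sheaves, one for each simple object $\nu$. External products over disjoint discs are
defined with the tensor product and the braiding of $\cM$ \cite[\S3.2]{KS}. Let $I_n$ be the
intermediate extension to $\Sym^n$ of the shifted unitary local system $V[1]^{\boxtimes n}$.

We recall the main results of \cite[\S3.3 and Chapter 4]{KS}. Take any braided abelian
category with biexact tensor product.
\begin{itemize}
\item Graded bialgebras $Q$ with $Q_0=\one$ are equivalent to factorizable sequences $(F_n)$
of perverse sheaves on the $\Sym^n$, smooth along the diagonal strata. The Nichols algebra of
$V$ corresponds to $(I_n)$.
\item One recovers $Q_n$ as the stalk at the origin of the sheaf of sections of $F_n$ supported
on real divisors. The coproduct is the generalization map to real divisors with two clusters.
The product is the boundary map from divisors lying on two horizontal lines.
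\item Accordingly, the stalk and the costalk of $F_n$ at the origin are the parts of degree $n$
of the bar and the cobar complex of $Q$.
\end{itemize}

We now refine the stratification by the multiplicity of the point $0$. Let $\cF$ be the
category of sequences $G=(G_n)_{n\ge0}$ of $\cM$-valued perverse sheaves, smooth along these
strata, together with isomorphisms
\begin{equation}\label{eq:fact}
G_{n_0+\dots+n_r}\simeq G_{n_0}\boxtimes I_{n_1}\boxtimes\dots\boxtimes I_{n_r}
\quad\text{over }\prod_i\Sym^{n_i}(U_i).
\end{equation}
Here the $U_i$ are disjoint discs with $0\in U_0$. The isomorphisms must be compatible with
nesting of discs and with the factorization of $(I_n)$. Let $\sigma$ be the direct image under
the embeddings $\Sym^n\to\Sym^{n+1}$ which add the point $0$.

\begin{prop}\label{pr:equiv}
The category $\cF$ is equivalent to that of graded Yetter-Drinfeld modules
$Y=\bigoplus_{n\ge0}Y_n$ over $B$ with all $Y_n\in\cM$. The functor $\sigma$ raises levels by
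one. If $G$ corresponds to $Y$, then the stalk of $G_n$ at the origin has cohomology
$\Tor_p(Y)_n$ in degree $-p$, and the costalk has cohomology $\Cot^q(Y)_n$ in degree $q$.
\end{prop}
\begin{proof}
We apply \cite{KS} to $\cM\oplus\cM\varepsilon$, where $\varepsilon\otimes\varepsilon=0$. A
bialgebra in this category with first summand $B$ is the same thing as a Hopf bimodule over
$B$. The latter has the form $Y\otimes B$ for a Yetter-Drinfeld module $Y$ \cite{BD}. We place
$Y_n$ in degree $n+1$. The modules $Y$ then correspond to sequences $(F_n)_{n\ge1}$ with
isomorphisms
\[
F_{n_0+\dots+n_r}\simeq\bigoplus_iI_{n_0}\boxtimes\dots\boxtimes F_{n_i}\boxtimes\dots
\boxtimes I_{n_r}.
\]
Let $\pi:\Sym^n\times\CC\to\Sym^{n+1}$ be the finite map which adds the point $0$ to a divisor
and translates the result by $w\in\CC$. For $G\in\cF$, the sheaves
$F_{n+1}=\pi_*(G_n\boxtimes\CC[1])$ form such a sequence. The $i$-th summand comes from
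$w\in U_i$.

We check by induction on $n$ that this functor is an equivalence. Away from the origin,
objects and morphisms at step $n$ are determined by factorization. Let $i$ be the inclusion of
$\{0\}\times\CC$ and $j$ that of its complement. An extension of a complex $K$ from the
complement is given by a complex on the line and a map to it from $i^*j_*K$. Extensions of
morphisms of perverse sheaves are governed by the exact sequence
\begin{equation}\label{eq:glue}
0\to\Hom(i^*K,i^!K')\to\Hom(K,K')\to\Hom(j^*K,j^*K')\to\Hom(i^*K,i^!K'[1]).
\end{equation}
Now $\{0\}\times\CC$ is the full preimage of the line of divisors supported at one point, and
it maps isomorphically onto that line. By proper base change, $\pi_*$ does not alter the gluing
data on the line. This gives the inductive step.

The $\varepsilon$-parts of the bar and cobar complexes compute $\Tor(Y)$ and $\Cot(Y)$ with a
shift by one, whence the formulas for stalks and costalks. Finally, by proper base change the
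Hopf bimodule is computed on $\Sym^n\times\CC$, from the real locus and the loci with two
clusters. Adding the point $0$ respects these loci, and only increases the multiplicity of the
cluster containing $w$. So it only shifts the grading.
\end{proof}

From now on we identify $G$ with $Y$. Let $\IC_\lambda$ be the sequence of intermediate
extensions of $\lambda\boxtimes V[1]^{\boxtimes n}$, with $\lambda$ placed at $0$. For $n>0$
its stalk and costalk vanish in degree $0$. It is therefore generated and cogenerated by its
level $0$, and $\sigma^m\IC_\lambda=L(\lambda,m)$. In particular $[G:L(\mu,k)]$ is the
multiplicity of the skyscraper sheaf at the origin in the component $G_{k,\mu}$.

\subsection{Projective objects}
A complex which is smooth along a $\CC^\times$-stable stratification has a monodromy
automorphism, given by transport along the unit circle \cite{Ver}. It commutes with all
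morphisms and acts trivially on the stalk at a fixed point. We write $\mathfrak n$ for the
logarithm of its unipotent part. Let $z$ be a function of weight one, and let $N$ be the
logarithm of the unipotent part of the monodromy of the nearby cycles $\psi_z$. Since the unit
circle carries $z$ once around $0$, we have
\begin{equation}\label{eq:mono}
\pm N=\mathfrak n_{\psi_zK}-\psi_z(\mathfrak n_K),
\end{equation}
with a sign depending only on conventions.

Fix a prime $\ell$ which exceeds the top level of $B$ and does not divide the order of any
twist of $\cM$.

\begin{lem}\label{lem:clean}
For $n>0$, the intermediate extension of
$(\lambda\boxtimes V[1]^{\boxtimes n})\otimes\prod_ix_i^{\pm1/\ell}$ has zero stalk at the
origin.
\end{lem}
\begin{proof}
For $n<\ell$ its monodromy automorphism has no eigenvalue $1$, so the stalk is zero. Now tensor
$\cM$ with the Yetter-Drinfeld modules over $\ZZ/\ell$. Give $V$ the degree of a generator, and
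give $\lambda$ a suitable faithful character. Our sheaves then form a simple object $L(\alpha)$
for this larger category. By the case $n<\ell$, the kernel of $\Delta(\alpha)\to L(\alpha)$
has no generators in levels below $\ell$. So it is zero, $L(\alpha)$ is free, and all the
stalks with $n>0$ vanish.
\end{proof}

Let $\cK_{\lambda,n}$ be the intermediate extension to $\Sym^n\times\CC_z$ of
\[
(\lambda\boxtimes V[1]^{\boxtimes n})\otimes\prod_i(1-z/x_i)^{1/\ell}\,[1],
\]
and put $\cT_{\lambda,n}=\psi_z\cK_{\lambda,n}$. For $x_i$ away from $0$ and $z$ small, the
factor $(1-z/x_i)^{1/\ell}$ has a canonical branch. Hence $\cT_\lambda\in\cF$, and $N$ is an
endomorphism of it. Since $\mathfrak n$ vanishes on $\cK_{\lambda,n}$, formula \eqref{eq:mono}
shows that $N$ commutes with all morphisms $\sigma^m\cT_\lambda\to\sigma^{m'}\cT_\mu$.

\begin{prop}\label{pr:proj}
The object $\cT=\bigoplus_\lambda\cT_\lambda$ has finite length, and it is a projective
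generator of $\cZ$. Its stalks and costalks at the origin lie in degree $0$.
\end{prop}
\begin{proof}
By homogeneity, the stalk of $\cT_{\lambda,n}$ at the origin is $R\Gamma(\Sym^n,\cG_n)$, where
$\cG_n$ is the perverse sheaf $\cK_{\lambda,n}|_{z=1}[-1]$. By Artin's vanishing theorem it
lies in degrees $\le0$.

Near a divisor containing $0$ or $1$, the sheaf $\cG_n$ is a sum of external products whose
first factor is as in Lemma~\ref{lem:clean}. So it vanishes at such divisors. Let
$\overline{\cG}_n$ be its direct image in $\Sym^n(\mathbb P^1)=\mathbb P^n$, which is perverse.
By the same product structure, $\overline{\cG}_n$ vanishes on the whole hyperplane of divisors
containing $1$. Its cohomology is then the compactly supported cohomology of the affine
complement, which lies in degrees $\ge0$. Thus the stalk lies in degree $0$. So does the
costalk, because $\cT_{\lambda,n}$ is the conjugate of its Verdier dual. Hence $\cT_\lambda$ is
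free and cofree.

Let $[B]=\sum_n[B_n]u^n\in K_0(\cM)[u]$. The Euler characteristics of the stalks of the $I_n$
at the origin have generating series $[B]^{-1}$. Integrating with respect to the Euler
characteristic over the symmetric products of $\CC\setminus\{0,1\}$, we get
\[
\sum_n[\Tor_0(\cT_\lambda)_n]u^n=[\lambda]\,([B]^{-1})^{\chi(\CC\setminus\{0,1\})}
=[\lambda][B].
\]
So $\cT_\lambda$ has finite length, and it is projective by Lemma~\ref{lem:ss}. It has an
indecomposable summand whose lowest level is $\lambda$. These summands are pairwise
non-isomorphic, even up to shift, so by counting they are all the indecomposable projective
objects of $\cZ$.
\end{proof}

\section{The basic algebra of the double}\label{se:basic}

\subsection{Hodge structures}
We use real mixed Hodge modules and structures endowed with an action of $\CC$. Tensor
products are over $\CC$, and Tate twists are trivialized. Polarizations are real forms for
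which $\sqrt{-1}$ is skew. The Weil operator is denoted by $C$. We need the following facts
from \cite{Sa1,Sa2,Sa3}.
\begin{enumerate}
\item[(a)] The intermediate extension of a unitary local system with local monodromies of
finite order is a polarized pure Hodge module. Pure modules decompose by strict support and
have semisimple underlying perverse sheaves. External products of polarizations are
polarizations. Intermediate extensions and nearby cycles commute with external products and
with restriction to analytic open sets.
\item[(b)] If $K$ is polarized of weight $w+1$, then the weight filtration of $\psi_zK$ is the
monodromy filtration of $N$ centered at $w$. The map $N$ has type $(-1,-1)$ and is skew for the
induced pairing $S$. The form $S(\cdot,N^l\cdot)$ polarizes the primitive part of $\Gr^W_{w+l}$.
\item[(c)] For algebraic mixed Hodge modules $K,K'$, the space $\Hom(K,K')$ of morphisms of the
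underlying perverse sheaves is a mixed Hodge structure, and evaluation is a morphism of mixed
Hodge modules. It is pure when $K$ and $K'$ are. Consequently, a map lies in $W_k$ if and only
if it sends each $W_jK$ into $W_{j+k}K'$.
\item[(d)] If $K$ is pure of weight $w$ on $\Sym^n$ and smooth along our strata, then the
cohomology of degree $i$ of its stalk at the origin is pure of weight $w+i$. Indeed, it agrees
with global cohomology, so that both weight inequalities apply.
\end{enumerate}

We give $I_n$ weight $n$. A \emph{Hodge object} is an object $G\in\cF$ of finite length whose
terms are mixed Hodge modules, in such a way that \eqref{eq:fact} is an isomorphism of analytic
mixed Hodge modules. Its weight filtration is $W_jG=(W_{n+j}G_n)_n$. By (a) and (b),
$\IC_\lambda$ is a pure Hodge object of weight $0$, and $\cT$ is a Hodge object with weights
centered at $0$. We fix a polarized line $\mathbb L$ of weight one, and from now on $\sigma$
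includes a twist by $\mathbb L$. Then $\sigma$ preserves weights.

\begin{lem}\label{lem:hom}
Statement {\rm(c)} holds for $\Hom_\cF(G,G')$ when $G$ and $G'$ are Hodge objects.
\end{lem}
\begin{proof}
We must see that compatibility with \eqref{eq:fact} defines a mixed Hodge substructure of
$\prod_{k\le n}\Hom(G_k,G'_k)$. Consider the iterated nearby and vanishing cycles along local
coordinates at the points of the open set in \eqref{eq:fact}. They are exact functors to mixed
Hodge structures. Together they are faithful on perverse sheaves, as one sees at a general
point of the support. After applying them, compatibility becomes the vanishing of a family of
morphisms of mixed Hodge structures. It remains to pass to the limit over $n$, which stabilizes
because all the spaces are finite dimensional.
\end{proof}

\subsection{The Hodge-Riemann relations}

\begin{prop}\label{pr:hr}
The category $\cZ$ is equivalent to that of finite dimensional modules over a graded algebra
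$\Lambda=\bigoplus_{j\ge0}\Lambda_j$ with $\Lambda_0=\bigoplus_\lambda\CC e_\lambda$. This
algebra has a second grading by level, a central element $N\in\Lambda_2$ of level $0$, and an
antilinear anti-automorphism $*$ which preserves degrees and reverses levels, with
\[
e_\lambda^*=e_\lambda,\qquad N^*=-N,\qquad a^{**}=(-1)^ja\quad(a\in\Lambda_j).
\]
On each block there are an integer $d\ge0$, signs $s_\lambda=\pm1$, and a linear form $\int$
supported in degree $2d$ and level $0$, such that:
\begin{enumerate}
\item $\Lambda_j=0$ for $j>2d$, and $N^{d-j}:\Lambda_j\to\Lambda_{2d-j}$ is bijective for
$j\le d$;
\item $\int a^*aN^{d-j}>0$ if $0\ne a\in\Lambda_j$ is \emph{primitive}, that is, if $j\le d$
and $aN^{d-j+1}=0$;
\item $\int ab=(-1)^j\int ba$ for $a\in\Lambda_j$;
\item if $e_\mu\Lambda_je_\lambda\ne0$, then $s_\lambda s_\mu=(-1)^j$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E=\End_\cZ(\cT)=\bigoplus_m\Hom_\cF(\sigma^k\cT,\sigma^{k+m}\cT)$, with $k\gg0$. By
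Lemma~\ref{lem:hom} it is an algebra in mixed Hodge structures. Its weights are $\le0$, since
its elements commute with $N$. Deligne's splitting identifies $E$ with
$\overline E=\Gr^WE$, preserving $N$ and levels.

The pairing $S$ is compatible with \eqref{eq:fact} by (a). So the adjoint $a^\dagger$ of a
morphism in $\cF$ is again a morphism in $\cF$. This defines an antilinear anti-automorphism
$\dagger$ of $E$ and of $\overline E$, which reverses levels.

Take the summand of $\Gr^W\cT_{k,\mu}$ supported at the origin, and twist it by
$\mathbb L^{-k}$. Let $U_\mu$ be the sum of these over $k$. It is a graded Hodge structure of
dimension $[\cT:L(\mu)]$. By (b), $N^l$ maps its part of weight $l$ isomorphically onto that of
weight $-l$, and $S$ is a symmetric form on it. We normalize signs so that
\begin{equation}\label{eq:pol}
S(Cy,N^ly)>0\quad\text{for $y\neq0$ primitive of weight $l$.}
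\end{equation}
The algebra $\overline E$ acts on $\bigoplus_\mu U_\mu$, compatibly with $C$ and with
adjoints. The action is faithful, since the image in $\Gr^W\cT$ of an element acting by zero
has no composition factor. So $\dagger$ is an involution of $\overline E$ commuting with $C$.
We put $a^*=C(a)^\dagger$. Then $N^*=-N$, and $a^{**}=(-1)^ja$ in weight $-j$.

The subalgebra $\overline E_0$ acts faithfully on the primitive parts, and it is stable under
adjoints for the positive form \eqref{eq:pol}. Hence it is semisimple, and $J=W_{-1}E$ is the
radical of $E$.

Let $P_\mu$ be the projective cover of $L(\mu)$. Since $\Gr^W$ is exact, an idempotent $e\in E$
acts on $U_\mu/\overline E_{<0}U_\mu$ with rank $[e(\cT/J\cT):L(\mu)]$. This is also its rank
on the simple $E$-module $\Hom(P_\mu,\cT)/J\,\Hom(P_\mu,\cT)$. So the two modules are
isomorphic. Thus $U_\mu$ is generated by its part $U_\mu^{\rm top}$ of highest weight $d_\mu$,
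and $\overline E_0=\prod_\mu\End(U_\mu^{\rm top})$.

Choose an eigenvector $y_\mu\in U_\mu^{\rm top}$ of $C$ which is homogeneous for the level. Let
$e_\mu\in\overline E_0$ be the orthogonal projection onto $\CC y_\mu$, so that $e_\mu^*=e_\mu$.
The map $\overline Ee_\mu\to U_\mu$, $a\mapsto ay_\mu$, is onto. It is bijective, as both sides
have dimension $\dim\Hom(P_\mu,\cT)$. We define
$\Lambda_j=\bigoplus_{\lambda,\mu}e_\mu\overline E_{-j}e_\lambda$.

Now $e_\mu\Lambda e_\lambda$ satisfies (1) with $d=d_\lambda$. If it is non-zero, applying $*$
gives $d_\lambda=d_\mu$. This proves (1). In particular $N^de_\lambda$ spans a left ideal, so
$\tau_\lambda=t(N^de_\lambda)$ is non-zero, where $t$ is as in Lemma~\ref{lem:trace}.

Let $0\ne a\in e_\mu\Lambda_je_\lambda$ be primitive. By (1), $a^*aN^{d-j}=cN^de_\lambda$ for a
scalar $c$. Applying $*$ we see that $c$ is real. Moreover
\[
S(C(ay_\lambda),N^{d-j}ay_\lambda)=c\,S(Cy_\lambda,N^dy_\lambda),
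\]
so $c>0$ by \eqref{eq:pol}. The same argument for $a^*$ gives
$(-1)^jaa^*N^{d-j}=c'N^de_\mu$ with $c'>0$. Since $t$ is a trace,
\[
c\,\tau_\lambda=(-1)^jc'\tau_\mu.
\]
We may therefore rescale $t$ on the block so that all $\tau_\lambda$ are real. Let $s_\lambda$
be the sign of $\tau_\lambda$, and put $\int a=\sum_\lambda s_\lambda t(e_\lambda ae_\lambda)$
for $a\in\Lambda_{2d}$. Then (4) holds for primitive elements, hence for all elements by (1).
Statements (2) and (3) follow.
\end{proof}

\subsection{Koszulity}

\begin{prop}\label{pr:koszul}
The algebra $\Lambda$ is Koszul, and each $\Delta(\alpha)$ has a linear projective resolution.
Moreover
\begin{equation}\label{eq:dim}
\dim\Ext_\cZ^i(L(\lambda),L(\mu))=\sum_{p+q=i}\sum_\nu
[\Tor_pL(\lambda):\nu]\,[\Tor_qL(\mu):\nu].
\end{equation}
The ring $R$ is concentrated in even degrees, and no simple object of $\cM$ occurs in both
$\Tor_p(\one)$ and $\Tor_q(\one)$ when $p+q$ is odd.
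\end{prop}
\begin{proof}
For a Hodge object $G$, Deligne's splitting makes $\Hom_\cZ(\cT,G)$ a graded $E$-module. For
$G=\sigma^k\IC_\lambda$ this module is simple of weight $-d$, a number which depends only on
the block. By \eqref{eq:adj}, $\Hom_\cZ(\cT,\nabla(\alpha))$ is dual to a sum of stalks of the
$\sigma^m\cT$. So it is a graded $E$-module too.

Fix $p$ and let $G=\sigma^k\IC_\lambda$ with $k\gg0$. The evaluation map
$\bigoplus_m\Hom_\cF(\sigma^m\cT,G)\otimes\sigma^m\cT\to G$ is a surjective morphism of Hodge
objects. Repeating this with its kernel, we get the first $p+2$ terms of a projective
resolution by Hodge objects. Their stalks lie in degree $0$, so they compute the stalks of $G$
together with their weights. Hence the first isomorphism in \eqref{eq:adj} respects weights.

By (d), $\Tor_p(G)$ is pure of weight $n-p$ in level $n$. This says that $\nabla(\alpha)$ has a
linear injective resolution. The duality defined by $*$ fixes each $L(\alpha)$, so it exchanges
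$\nabla(\alpha)$ and $\Delta(\alpha)$. Thus $\Delta(\alpha)$ has a linear projective
resolution, and $\Cot^qL(\mu)\simeq\Tor_qL(\mu)$.

Apply now Lemma~\ref{lem:ss} to two simple objects. All terms of total degree $i$ have internal
degree $i$. So the spectral sequence degenerates, which gives \eqref{eq:dim}, and $\Lambda$ is
Koszul.

In particular $A$ is generated by $A_0$ and $A_1$. By Proposition~\ref{pr:hr}\,(4),
$e_\mu A_ie_\lambda\ne0$ implies $s_\lambda s_\mu=(-1)^i$, so $R$ is even. If $\nu$ occurs in
$\Tor_p(\one)$, then $\Ext^p(\one,L(\nu))\neq0$ by \eqref{eq:dim}, and $s_\nu=(-1)^ps_\one$.
\end{proof}

\subsection{A deformation}
Let $\partial$ be the derivation of $\Lambda$ which multiplies each element by its level.

\begin{prop}\label{pr:def}
There is a flat graded deformation $\widetilde\Lambda$ of $\Lambda$ over
$\CC[\eta]/(\eta^2)$, with $\deg\eta=2$, and a lift $\widetilde N$ of $N$ of degree $2$, such
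that $[\widetilde N,a]=\pm\eta\,\partial a$ for all $a$.
\end{prop}
\begin{proof}
Over $z\neq0$, tensor $\cK_{\lambda,n}$ with the local system $(\prod x_i)^\eta$ of monodromy
$1+\eta$, and extend by zero across $\prod x_i=0$. By Lemma~\ref{lem:clean} this is a flat
deformation of $\cK_{\lambda,n}$. Taking nearby cycles we get a flat deformation
$\widetilde\cT$ of $\cT$. It satisfies \eqref{eq:fact} with each $I_{n_i}$ twisted by
$(\prod x)^\eta$, and so do its shifts. Let $\widetilde N$ be its monodromy logarithm.

By \eqref{eq:mono}, $\pm\widetilde N=\mathfrak n-(n-m)\eta$ on $(\sigma^m\widetilde\cT)_n$.
Since $\mathfrak n$ commutes with all morphisms, we have $[\widetilde N,a]=\pm(m'-m)\eta a$ for
$a:\sigma^m\widetilde\cT\to\sigma^{m'}\widetilde\cT$.

Every morphism $\sigma^m\cT\to\sigma^{m'}\cT$ lifts to a morphism compatible with the twisted
factorization. We argue by induction on $n$, using \eqref{eq:glue} at the origin. The stalks
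and costalks of $\widetilde\cT$ are free modules placed in degree $0$, by
Proposition~\ref{pr:proj}. So the last term of \eqref{eq:glue} vanishes, and reduction modulo
$\eta$ is onto on the first term. This provides the lift.

We obtain a flat deformation of $E$. Lifting the $e_\lambda$ in level $0$, we obtain one of
$\Lambda$. Write its product as $ab+\eta f(a,b)$, and write $\widetilde N=N+\eta b_0$. To make
it graded, we keep the component of degree $-2$ of $f$ and the component of degree $0$ of
$b_0$.
\end{proof}

\section{Modules over the Yoneda algebra}\label{se:modules}

Let $P=\bigoplus_\lambda P_\lambda\otimes W_\lambda$ be a projective object, and let
$W=\Hom(L,P)=\bigoplus_\lambda W_\lambda$. We grade $\End(P)$ by means of $\Lambda$. Since $A$
is the Koszul dual of $\Lambda$, the $A$-module structures on $W$ correspond to the elements
\[
\theta\in\End(P)_1\quad\text{with}\quad\theta^2=0.
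\]
The Koszul complex \cite{BGS} identifies $\Ext^*_A(W,W')$ with the cohomology of $\Hom(P,P')$,
compatibly with products. In particular $\Ext_A^*(A_0,W)=0$ if and only if $(P,\theta)$ is
exact. In that case $(P,\theta)$ gives a minimal periodic injective resolution of
$Y=\ker\theta$, and $\Ext^*(L,Y)$ consists of a copy of $W$ in each degree.

\begin{lem}\label{lem:fixed}
Let $W\neq0$ be a finite dimensional $A$-module graded by levels, with no proper non-zero
graded submodule. Then $W$ is trivial.
\end{lem}
\begin{proof}
The components of $W$ are indexed by pairs $\alpha=(\lambda,m)$. Choose $W_\alpha\ne0$ with $m$
maximal. For $i>0$ we have $\Ext_\cO^i(\Delta(\alpha),L(\alpha))=0$. So every class in
$\Ext_\cO^i(L(\alpha),L(\alpha))$ comes from
$\Ext_\cO^{i-1}(\mathrm{rad}\,\Delta(\alpha),L(\alpha))$. The radical has a linear resolution,
because $\Delta(\alpha)$ has one. Hence the class factors through the head of the radical,
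which is a sum of simple objects $L(\mu,k)$ with $k>m$. It follows that the class kills
$W_\alpha$. The graded submodule $W_\alpha A_+$ then misses $W_\alpha$, so it is zero, and
$W=W_\alpha$.
\end{proof}

\begin{prop}\label{pr:exact}
If $W$ is a non-trivial finite dimensional simple $A$-module, then $\Ext^*_A(A_0,W)=0$.
\end{prop}
\begin{proof}
The module $W$ belongs to a block with $d\ge1$. Fix Hermitian metrics on the $W_\lambda$. Then
$*$, $N$, $\partial$ and $\int$ extend to $\End(P)$, and (1)--(3) of Proposition~\ref{pr:hr}
hold there. We call $\theta$ \emph{bad} if it defines a simple module and $(P,\theta)$ is not
exact. We must show that a bad $\theta$ defines a trivial module.

\smallskip
\emph{Step 1. If $\theta$ is bad, then $\int\theta\,\partial(\theta)N^{d-1}=0$.}
In the deformation of Proposition~\ref{pr:def} we have $\theta^2=\eta c$ with
$c\in\End(P)_0$. Since $c$ commutes with $\theta$, it is a scalar. Let $x\in P$ satisfy
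$\theta x=0$. For a lift $\tilde x$ we have $\theta\tilde x=\eta y$, and then $\theta y=cx$. As
$(P,\theta)$ is not exact, $c=0$.

For degree reasons $\widetilde N^d\theta=\eta u$ and $\theta\widetilde N^d=\eta u'$. From $c=0$
we get $u\theta=0=\theta u'$. Also $u-u'=\pm dN^{d-1}\partial\theta$. The claim follows, since
\[
\int\theta(u-u')=\int\theta u=-\int u\theta=0.
\]

\smallskip
On $\End(P)_1$ we have the scalar product $\langle a,b\rangle=\int a^*bN^{d-1}$. The group
$\Gamma=\prod_\lambda\mathrm{GL}(W_\lambda)$ acts by conjugation. We call $\theta$
\emph{minimal} if it has minimal norm in its $\Gamma$-orbit. The orbit of a simple module is
closed, so it contains a minimal element.

\smallskip
\emph{Step 2. If $\theta$ is minimal, then $F=\theta\theta^*+\theta^*\theta$ is zero.}
For every $x\in\End(P)_0$,
\[
0=\langle\theta,x\theta-\theta x\rangle=-\int xFN^{d-1}.
\]
So $FN^{d-1}=0$. This settles the case $d=1$, and shows that $F$ is primitive if $d\geq2$. We
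have $F^*=-F$. Since $\theta^2=\theta^{*2}=0$,
\[
\int F^2N^{d-2}=\int(\theta\theta^*\theta\theta^*+\theta^*\theta\theta^*\theta)N^{d-2}=0
\]
by (3). Hence $F=0$ by (2).

Therefore $\theta_\zeta=\theta+\zeta\theta^*$ has square zero for all $\zeta\in\CC$.

\smallskip
\emph{Step 3. If $\theta$ is minimal, the dimension of the homology of $(P,\theta_\zeta)$ does
not depend on $\zeta$.}
Let $\Omega=\Hom(\Lambda,P)$ be the vector space underlying $P$. By (1), the action of $N$ on
it is part of an $\mathfrak{sl}_2$-triple with lowering operator $N'$. Let
$w=e^Ne^{-N'}e^N$. If $x$ is primitive of degree $d-l$, then
\[
w(N^ix)=(-1)^i\frac{i!}{(l-i)!}N^{l-i}x.
\]
By (2) and $N^*=-N$, the form $\int x^*w(y)$ is a scalar product on $\Omega$.

For $a\in\End(P)_1$ put $a^\flat=w^{-1}aw$. The adjoint of $a$ is $(a^*)^\flat$. As $a$ has
degree one and commutes with $N$, we have $a^\flat=\pm[N',a]$, with a sign independent of $a$.
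Write $\{\,,\}$ for the anticommutator. Applying $[N',\cdot]$ to
$\theta^2=\theta^{*2}=\{\theta,\theta^*\}=0$ gives
\[
\{\theta,\theta^\flat\}=\{\theta^*,\theta^{*\flat}\}=0,\qquad
\{\theta^*,\theta^\flat\}=-\{\theta,\theta^{*\flat}\}.
\]
The Laplacian of $\theta_\zeta$ is thus
\[
\{\theta+\zeta\theta^*,\theta^{*\flat}-\overline\zeta\theta^\flat\}
=(1+|\zeta|^2)\{\theta,\theta^{*\flat}\}.
\]
Its kernel computes the homology, and is independent of $\zeta$.

\smallskip
\emph{Step 4.} Let $\theta$ be bad and minimal. Simplicity is an open condition, so
$\theta_\zeta$ is bad for small $\zeta$. We apply Step 1 to $\theta_\zeta$ and take the
coefficient of $\zeta$. Since $\int\partial(\cdot)=0$, we get
\[
0=\int(\theta^*\partial\theta+\theta\,\partial\theta^*)N^{d-1}
=2\langle\theta,\partial\theta\rangle.
\]
Let $\CC^\times$ act on $\End(P)$ by levels. We have shown that a bad and minimal $\theta$ is a
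critical point of the norm on its $(\Gamma\times\CC^\times)$-orbit. By the theorem of Kempf and
Ness \cite{KN}, these critical points form a single orbit of the maximal compact subgroup.

Now act on $\theta$ by $2\in\CC^\times$. The result is bad, so a minimal element of its
$\Gamma$-orbit is another critical point. Hence the stabilizer in $\CC^\times$ of the orbit
$\Gamma\theta$ contains an element of modulus $2$. Being algebraic, it is all of $\CC^\times$.
So $\partial\theta=[x,\theta]$ for some $x\in\End(P)_0$. The generalized eigenspaces of $x$
grade the simple module $W$ by levels, and $W$ is trivial by Lemma~\ref{lem:fixed}.
\end{proof}

\begin{prop}\label{pr:fg}
The algebra $R$ is finitely generated, and $A$ is a finite $R$-module.
\end{prop}
\begin{proof}
By the Artin-Tate lemma it suffices to prove the second statement. Assume that it fails. Let
$W$ be given by Lemma~\ref{lem:pi}. By Proposition~\ref{pr:exact} the corresponding
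$(P,\theta)$ is exact. So $Y=\ker\theta$ is not projective, and $R_+$ kills $\Ext^*(L,Y)$. Then
each homogeneous element of $R_+$ acts nilpotently on $Y$ in the derived category, hence also
on $Y'=Y\otimes Y^*$.

The object $Y'$ has the periodic complete resolution $(P\otimes Y^*,\theta\otimes1)$. So its
Tate cohomology $\widehat{\Ext}{}^*(L,Y')$ consists of a copy, in each degree, of a finite
dimensional $A$-module $W'$. We have $W'e_\one=\widehat{\Ext}{}^0(Y,Y)\neq0$. Choose a
composition factor $W''$ with $W''e_\one\ne0$. It is killed by $R_+=e_\one A_+e_\one$. Thus the
submodule $W''e_\one A_+$ is proper, hence zero, and $W''$ is trivial.

We get a contradiction by showing that $W'$ has no trivial composition factor. Consider the
functors $\varinjlim_n\Ext_A^p(A/A_{\ge n},-)$. They all vanish on non-trivial finite
dimensional simple modules, by Proposition~\ref{pr:exact}. For $p>0$ they vanish on trivial
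modules too, because $\Ext_A^p(A/A_{\ge n},A_0)$ is finite dimensional and lives in internal
degrees $\ge n$. So on $W'$ they vanish for $p>0$, and for $p=0$ they count the trivial
factors.

Since $\Lambda$ is Koszul, $R\Hom(L,L)$ is formal. The homotopy category of complexes of
injective $\Lambda$-modules is then the derived category of dg modules over $A$ \cite{Kra}, and
$\Lambda$ corresponds to $A_0$. The complete resolution of $Y'$ corresponds to a dg module $Q$
with cohomology $\widehat{\Ext}{}^*(L,Y')$. Its exactness means that $R\Hom_A(A_0,Q)=0$. Hence
$R\Hom_A(A/A_{\ge n},Q)=0$ for all $n$.

As $A$ has finite global dimension, we have convergent spectral sequences
$\Ext^p_A(A/A_{\ge n},H^*Q)\Rightarrow0$. Their direct limit is concentrated in the column
$p=0$. This column therefore vanishes, and $W'$ has no trivial factor.
\end{proof}

\section{The symplectic singularity}\label{se:symp}

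Let $R$ be a normal Gorenstein domain. Recall from \cite{VdB} that a \emph{non-commutative
crepant resolution} of $R$ is an algebra $\End_R(M)$, with $M$ reflexive, which has finite
global dimension and is a maximal Cohen-Macaulay $R$-module.

We use the following result on homologically homogeneous rings \cite{BH}, \cite[Theorems 1.1 and
2.3]{SVdB}. Consider an indecomposable finitely generated $\CC$-algebra which is finite over
its center and has finite global dimension. Suppose that all its simple modules have the same
projective dimension $n$. Then it is prime, and maximal Cohen-Macaulay over its center. The
center is a normal Cohen-Macaulay domain of dimension $n$ with rational singularities.

\begin{thm}\label{th:main}
Let $d$ be the integer of the principal block of $\Lambda$. Then $X=\mathrm{Spec}\,R$ is a
conical symplectic singularity of dimension $2d$, with a form of degree $2$. The principal
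block of $A$ is a non-commutative crepant resolution of $R$. The action of $\CC^\times$ on $X$
by levels is Hamiltonian, and its only fixed point is the vertex.
\end{thm}
\begin{proof}
In this proof $\Lambda$ and $A$ denote the principal blocks. The global dimension of $A$ is
$2d$, the length of the Koszul complex. Its simple modules are finite dimensional by
Proposition~\ref{pr:fg}. Let $W\neq0$ be a finite dimensional module, given by $(P,\theta)$.
The form $\int$ vanishes on coboundaries of $\End(P)$, and
\begin{equation}\label{eq:vol}
\int N^d>0\quad\text{in }\End(P).
\end{equation}
So $\Ext_A^{2d}(W,W)\ne0$, and the quoted result applies with $n=2d$. Since $A$ is prime, the
map $a\mapsto ae_\one$ from its center to $R$ is injective. It has the section
$r\mapsto r\otimes\mathrm{id}$. Thus $R$ is the center of $A$.

\smallskip
\emph{The resolution.} Let $h_\Lambda$ and $h_A$ be the matrices of Hilbert series. By
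Koszulity $h_A(v)=h_\Lambda(-v)^{-1}$. By Proposition~\ref{pr:hr}\,(1),
$h_\Lambda(1/v)=v^{-2d}h_\Lambda(v)$. Therefore
\[
h_A(1/v)=v^{2d}h_A(v).
\]
One of the entries of $h_A$ is the Hilbert series of $R$. By Stanley's criterion
\cite[Theorem 4.4]{Sta}, the Cohen-Macaulay domain $R$ is Gorenstein, with canonical module
$R(-2d)$. By graded local duality, $\Hom_R(A,R)$ then has the same Hilbert series as $A$.

Let $M=e_\one A$, a maximal Cohen-Macaulay $R$-module. Since $A$ is prime and
$e_\one Ae_\one=R$, the algebra $A$ embeds in $\End_R(M)$, with equality over the field of
fractions. The trace of $M$ gives an injective map $A\to\Hom_R(A,R)$ of degree $0$. By the
equality of Hilbert series it is bijective. As $R$ is normal, the trace takes values in $R$ on
all of $\End_R(M)$. So every element of $\End_R(M)$ pairs with $A$ as some element of $A$ does,
and $A=\End_R(M)$.

\smallskip
\emph{The form.} On the smooth locus $X^{\rm reg}$ the module $M$ is locally free. Its fibers
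$W_x$ form a family of $A$-modules. Local trivializations of the $Me_\lambda$ describe this
family by a regular map $x\mapsto\theta(x)\in\End(P)_1$ with $\theta^2=0$. Define a $1$-form by
\[
\beta=\int\theta\,\mathrm{d}\theta\,N^{d-1}.
\]
A change of trivialization conjugates $\theta$ and $\mathrm{d}\theta$, and adds to
$\mathrm{d}\theta$ a commutator $[g,\theta]$ with $g$ of degree $0$. Since
\[
\int\theta[g,\theta]N^{d-1}=-2\int g\theta^2N^{d-1}=0,
\]
the form $\beta$ is well defined on $X^{\rm reg}$. It has degree $2$ and level $0$. The closed
form $\omega=\mathrm{d}\beta$ is given by
\[
\omega(u,u')=2\int\mathrm{d}\theta(u)\,\mathrm{d}\theta(u')\,N^{d-1}.
\]

Near $x\in X^{\rm reg}$ the module $M$ gives a Morita equivalence between $A$ and $R$. It
identifies the algebra $\Ext^*_A(W_x,W_x)$ with $\Ext_R^*(\CC_x,\CC_x)=\bigwedge T_xX$. Under
this identification the class of $\mathrm{d}\theta(u)$ corresponds to $u$. The central element
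$N$ defines a class in $\bigwedge^2T_xX$, and $\int$ defines a linear form on the line
$\bigwedge^{2d}T_xX$. By \eqref{eq:vol}, $N$ is a non-degenerate bivector and $\int$ is
non-zero. So $\omega$ is non-degenerate at $x$.

A variety with rational Gorenstein singularities and a symplectic form on its smooth locus is a
symplectic singularity \cite[Theorem 6]{Na1}. Hence $X$ is one.

\smallskip
\emph{The action.} The action by levels preserves $\beta$. The value of $\beta$ on its
generating vector field is then a moment map, which is regular on $X$ by normality. If $x$ is a
fixed point, the fiber of $M$ at $x$ is a non-zero module graded by levels. By
Lemma~\ref{lem:fixed}, $R_+$ acts nilpotently on it, so $x$ is the vertex.
\end{proof}

\begin{rem}
The argument with \eqref{eq:vol} shows that every block of $A$ is prime. So the support variety
in $X$ of a simple object of $\cZ$ is irreducible and depends only on its block. Its dimension
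is the integer $2d$ of that block, and the Loewy length of the projective cover is $2d+1$.
\end{rem}

\section{Pointed Hopf algebras}\label{se:hopf}

In this section $H$ is as in the introduction, $K$ is its coradical, $\cM$ is the category of
Yetter-Drinfeld modules over $K$, and $V\in\cM$ is the infinitesimal braiding. We combine the
last assertion of Proposition~\ref{pr:koszul}, which we call parity, with the criteria of
\cite{AAM,AKM}. Recall that for a Nichols algebra $\nic(U)$ we have $\Tor_0(\one)=\one$ and
$\Tor_1(\one)=U$, while $\Tor_2(\one)$ is the object of minimal relations.

\begin{prop}\label{pr:lift}
The Hopf algebra $H$ is a cocycle deformation of $\nic(V)\#K$.
\end{prop}
\begin{proof}
Let $Q$ be the diagram of $H$. Its dual $Q^*$ is generated by $U=V^*$. Suppose that
$Q^*\to\nic(U)$ is not injective, and let $Z$ be the lowest component of the kernel. Then $Z$
consists of primitive elements, and it is a quotient of $\Tor_2^{\nic(U)}(\one,\one)$. The
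algebra $\nic(U\oplus Z)$ is finite dimensional, because it embeds in the graded algebra of the
coradical filtration of $Q^*$. It has $\nic(U)$ as a retract. So $Z$ occurs in its $\Tor_1$ and
in its $\Tor_2$, against parity. Thus $Q=\nic(V)$.

By parity, $\Hom_\cM(\Tor_3(\one),\one)=0$. This is the third Hochschild cohomology group of
$Q$ in $\cM$ with trivial coefficients. When it vanishes, the main theorem of \cite{AAM} states
that $H$ is a cocycle deformation of $Q'\#K$, for a connected bialgebra $Q'$ in $\cM$ with
$\mathrm{gr}\,Q'\simeq Q$.

The primitive part of $Q'$ is $V$, and the map $T(V)\to Q'$ is onto. Suppose that it kills the
relations of $\nic(V)$ of degree less than $n$. Then it sends those of degree $n$ to primitive
elements. This defines a morphism $\Tor_2(\one)_n\to V$, which is zero by parity. By induction
$Q'$ is a quotient of $\nic(V)$, and the dimensions agree.
\end{proof}

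\begin{proof}[Proof of the Theorem]
A cocycle deformation does not change the tensor category of modules over the double. So
(1)--(3) follow from Propositions \ref{pr:lift}, \ref{pr:koszul}, \ref{pr:fg} and
Theorem~\ref{th:main}. The formula in (4) is \eqref{eq:dim} with $\lambda=\mu=\one$. By
\eqref{eq:adj}, each $m_\nu$ is the Hilbert series of a finite $R$-module. The largest order of
their poles at $v=1$ is the complexity of $\nic(V)$, and the formula shows that it is half of
$\dim X$.
\end{proof}

\begin{rem}
Namikawa's characterization of nilpotent orbit closures \cite{Na2} now gives a converse to the
theorem of Ginzburg and Kumar. If $R$ is generated in degree $2$, then $X$ is the closure of a
nilpotent orbit in a semisimple Lie algebra.
\end{rem}

\begin{rem}\label{rm:fk}
Let $\nic(V)$ be the Fomin-Kirillov algebra of dimension $12$, over $\mathbb{S}_3$. By
\cite{SV}, its Yoneda algebra is a polynomial ring over its quadratic dual, in one invariant
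class of degree $4$. In degree $n$, the quadratic dual has a basis indexed by the braid orbits
of $n$-tuples of transpositions. Counting these orbits, we find that the non-zero series
$m_\nu$ are
\[
\frac{1+v^4}{(1-v^2)(1-v^4)},\qquad\frac{v+v^3}{(1-v^2)(1-v^4)},\qquad
\frac{v^2}{(1-v^2)(1-v^4)}\quad\text{(twice)}.
\]
So $\dim X=4$, and the Hilbert series of $R$ is
\[
\frac{1+v^2+6v^4+v^6+v^8}{(1-v^2)^2(1-v^4)^2}.
\]
This is the Hilbert series of the singularity $\mathcal{Y}(6)$ of \cite{BBF}. We expect
$X\simeq\mathcal{Y}(6)$, but we have not proved it.

The Euler characteristic of the bar complex shows that the complexity bounds the multiplicity
of $-1$ as a root of the Hilbert series of $\nic(V)$. So the Fomin-Kirillov algebras of
dimensions $576$ and $8294400$ give symplectic singularities of dimensions at least $8$ and
$16$. We do not know whether these have appeared before.
\end{rem}

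\end{document}
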